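\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\inn}{Inn}
\DeclareMathOperator{\alt}{Alt}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\soc}{Soc}
\DeclareMathOperator{\rad}{Rad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\fA}{\mathfrak A}
\newcommand{\ov}{\overline}

\begin{document}

\title[Group intersection via graph isomorphism]{Intersection of permutation groups via graph isomorphism in almost polynomial time}
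\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The graph isomorphism problem reduces to the problem of intersecting two permutation groups, and since the early 1980s it has been asked whether the latter is harder. It is proved that, given an oracle for graph isomorphism, the intersection of arbitrary permutation groups of degree~$n$ can be found in deterministic time $n^{O(\log\log n)}$. The same bound follows for string isomorphism, setwise stabilizers, and centralizers.
\end{abstract}

\maketitle

\section{Introduction}

The fastest known algorithms for the graph isomorphism problem follow Luks~\cite{Luks82} in passing from graphs to permutation groups. Behind this approach stands the {\it group intersection problem}: given generators of $A,G\le\sym(\Omega)$, find generators of $A\cap G$. It is polynomial-time equivalent to coset intersection, to string isomorphism, and to finding the stabilizer of a set or the centralizer of an element in a permutation group~\cite{Hof,Luks93}. We refer to all of these as the {\it Luks problems}. Graph isomorphism reduces to each of them. Is there a reduction in the opposite direction? The question goes back to Hoffmann~\cite{Hof}. He thought it quite possible that the group problems are strictly harder, and connected this with the problem of representing permutation groups by small combinatorial structures.\medskip

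The connection is best seen in terms of Wielandt's closures. Two subgroups of $\sym(\Omega)$ are {\it $m$-equivalent} if they have the same orbits on $\Omega^m$, and the largest group $m$-equivalent to $G$ is its {\it $m$-closure}. A $2$-closed group is the automorphism group of an arc-colored graph on~$\Omega$. Accordingly, for $2$-closed groups, the intersection and stabilizer problems are equivalent to graph isomorphism, as shown by Ponomarenko~\cite{Pon}. A general group, however, can be far from all of its closures of small arity. For example, the Boolean polynomials of degree at most $k$, extended by $\GL_d(2)$, act on $\F_2^d\times\F_2$, and the resulting group is $m$-equivalent to the whole wreath product for every $m<2^{k+1}$. Additional vertices do not always help: a graph whose automorphism group is isomorphic to $\alt(n)$ has exponentially many vertices~\cite{Lie83}.\medskip

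The intersection can be found in polynomial time if one of the groups is solvable~\cite{BL83}. Ponomarenko and Vasil'ev use this to compute relative closures, and then the $2$-closures of supersolvable groups~\cite{PV20} and the $m$-closures of solvable groups for $m\ge3$~\cite{PV24}. For arbitrary groups, the Luks problems are solvable in quasipolynomial time~\cite{Bab}. The bound for graphs has recently been lowered to $n^{O(\log n)}$ \cite{HJ1} and then to $n^{o(\log n)}$ \cite{CL,HJ2}. As far as we know, no reduction of the Luks problems to graph isomorphism has been faster than solving them directly.

\begin{theorem}\label{main}
Given an oracle for graph isomorphism, the intersection of two permutation groups of degree $n$ can be found in deterministic time $n^{O(\log\log n)}$. The same is true for each of the Luks problems.
\end{theorem}

\begin{corollary}
If graph isomorphism can be tested in polynomial time, then the Luks problems can be solved in time $n^{O(\log\log n)}$. Graph isomorphism can be tested in time $n^{(\log\log n)^{O(1)}}$ if and only if the Luks problems can be solved in such time.
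\end{corollary}

Thus Hoffmann's question is answered up to a factor $\log\log n$ in the exponent. We do not know whether this factor can be removed. The proof depends on the classification of finite simple groups.\medskip

Theorem~\ref{main} is proved in Section~\ref{sec:main}. We never try to represent $G$ by a graph. It is enough to find, whenever $G\not\le A$, some proper subgroup of $G$ containing $A\cap G$. In Section~\ref{sec:env}, closures are used to find either such a subgroup or a point of an affine $G$-space that is fixed by $A\cap G$ but not by~$G$. The point is then replaced again and again by a point of a simpler space. This descent does not branch, so the costs of its steps add up. Each step requires a graph encoding of the vectors of an irreducible module, which is constructed in Sections~\ref{sec:sys} and~\ref{sec:enc}.\medskip

Several ingredients are borrowed. Equations are turned into graphs as in~\cite{CFI}, and long sums are eliminated by the characterization of polynomials through their restrictions to lines, familiar from low-degree testing~\cite{RS}. We also adapt the argument behind the Landazuri--Seitz bounds~\cite{LS} and a multiplicity sum of Chastkofsky and Jantzen (see~\cite{Hum}). Affine subproblems at abelian layers occur in the recent algorithms \cite{ADS,HJ2} as well, and supports for special linear groups, related to Lemma~\ref{support}, are used in \cite{CL,HJ2}.\medskip

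{\bf Notation.}

Throughout the paper, $n$ is the degree of the input groups and is assumed to be sufficiently large. Logarithms are binary, and implied constants are absolute. A quantity is said to be {\it moderate} if it is at most $n^{O(\log\log n)}$.

The letter $p$ denotes a prime not exceeding $n$, and $\K$ is the algebraic closure of~$\F_p$. The permutation module of a set $\Sigma$ is denoted by $\K[\Sigma]$ or $\F_p^\Sigma$.

The solvable radical, Fitting subgroup, and layer of a finite group $H$ are denoted by $\rad(H)$, $F(H)$, and $E(H)$. The group induced by $H$ on $\Sigma$ is denoted by~$H^\Sigma$.

\section{Groups and modules: preliminaries}

\subsection{Algorithms.}
Groups are given as permutation groups or as their quotients. We use without comment the deterministic polynomial-time algorithms for the following tasks:
\begin{itemize}
\item kernels and preimages, block systems, chief series, the subgroups named above, centralizers of normal subgroups, and intersections of cosets of two groups one of which normalizes the other \cite{KaL,Luks93};
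\item the natural actions of alternating and classical simple groups~\cite{Kan};
\item composition series and homomorphisms of modules over finite fields of characteristic at most $n$~\cite{Ron}.
\end{itemize}
The kernel of a linear representation is found by repeatedly intersecting it with the socle of the current quotient: the nonabelian minimal normal subgroups are tested one by one, and the abelian part is handled by~\cite{Luks92}. The stabilizer of a point whose orbit has length $s$ is found in time polynomial in $s$ and the input size.

\subsection{Simple groups.}
For a nonabelian simple group $T$, denote by $\mu(T)$ the minimal degree of a faithful permutation representation. Recall that $\mu(T)\le m$ if $T$ is a section of $\sym(m)$. Put $\rho(T)=1$ if $T\cong\PSL_2(q)$ for some~$q$, and $\rho(T)=2$ otherwise.

\begin{lemma}\label{simple}
There is a constant $c$ such that every nonabelian simple group $T$ has the following properties.
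\begin{enumerate}
\item[(i)] $\out(T)$ is solvable of order at most $(\log\mu(T))^c$, and the chief factors of its subgroups have rank at most $\rho(T)$. Every nontrivial projective representation of $T$ has degree greater than $\rho(T)$.
\item[(ii)] For every $p$, there is a nonidentity $p'$-element of $T$ whose $\aut(T)$-class has size at most $\mu(T)^c$.
\item[(iii)] If $T$ is a section of a finite subgroup of $\PGL_d(\K)$, then $T$ is of Lie type in characteristic $p$ or $\mu(T)\le d^c$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), see \cite[Chapter~5]{KL}. In (ii), take an element of bounded support if $T$ is alternating or classical of large dimension; in the other cases $|\aut(T)|\le\mu(T)^{O(1)}$. In (iii), the Feit--Tits theorem~\cite{FT} shows that either $T$ embeds into $\Sp_{2a}(2)$ with $2^a\le d$, so that $\mu(T)<d^2$, or $T$ embeds into $\PGL_d(\K)$. In the latter case, apply the degree bounds in \cite{LS} and \cite[Section~5.3]{KL}.
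\end{proof}

A nonidentity element of $T$ is said to be {\it small} if its $\aut(T)$-class has size at most~$\mu(T)^c$.

\subsection{Irreducible linear groups.}
For an irreducible module $M$, denote by $h(M)$ the least degree of a permutation module having $M$ as a composition factor.

\begin{lemma}\label{faithful}
Let $M$ be an irreducible module of a finite group $\Gamma$. Then $\Gamma/C_\Gamma(M)$ has a faithful transitive action of degree at most $h(M)$ whose permutation module has $M$ as a composition factor. In particular, the center of $\Gamma/C_\Gamma(M)$ has order at most $h(M)$.
\end{lemma}
\begin{proof}
Let $N\trianglelefteq\Gamma$ act trivially on $M$, and let $M$ occur in the permutation module of $\Gamma/S$. We show by induction on $|\Gamma|$ that $S$ can be replaced by a subgroup containing~$N$ without increasing the index. Assume that $N\not\le S$. The module $M$ occurs in the module induced from a composition factor $U$ of the permutation module of $SN/S$. By Clifford's theorem, $N$ acts trivially on~$U$. Hence $U$ is irreducible for $S$, and $h(U|_S)\le|SN:S|$. By induction, $U$ occurs in the permutation module of $S/S_1$, where $S_1\ge S\cap N$ and $|S:S_1|\le|SN:S|$. The subgroup $S_1N$ is as required. Now take $N=C_\Gamma(M)$. The last statement holds because the center of a transitive group is semiregular.
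\end{proof}

\begin{lemma}\label{wreath}
Let $W\le H\wr\sym(t)$ be transitive on the coordinates, and let the stabilizer of a coordinate induce $H$ on it. For each chief factor $Y$ of $W$ in the base group, there is a chief factor $Y_0=T^k$ of $H$, with $T$ simple, such that $Y\cong T^l$ and $l\le tk$. If $Y_0$ is abelian, then $Y$ is a composition factor of the module induced from~$Y_0$.
\end{lemma}
\begin{proof}
Intersect $W$ with the $t$th powers of the terms of a chief series of~$H$. Each resulting factor embeds into some $Y_0^t$. Its projections are $H$-invariant, so it is trivial or subdirect. It remains to recall that a subdirect product of copies of a nonabelian simple group is a direct power of that group.
\end{proof}

Let $H$ be a finite irreducible linear group of degree $d$ over an algebraically closed field. Put $F=F(H)$, $E=E(H)$, and $Z=Z(H)$. We say that $H$ is {\it reduced} if the following normal subgroups act homogeneously:
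\begin{equation}\label{list}
E,\qquad Z(F),\qquad \gamma_{s-1}(F)\ \text{ if $F$ has class } s\ge3.
\end{equation}
If $H$ is not reduced, then it is imprimitive by Clifford's theorem.

Let $H$ be reduced. The last two groups in~\eqref{list} are abelian and hence scalar. Therefore $F$ has class at most~$2$, $Z(F)=Z$, and $|F:Z|=e^2$, where $e$ is the degree of an irreducible constituent of~$F$. If $T_1,\ldots,T_k$ are the simple factors of $E/Z(E)$, then an irreducible constituent of $FE$ shows that
\begin{equation}\label{dim}
e\cdot(\rho(T_1)+1)\cdots(\rho(T_k)+1)\le d.
\end{equation}
Moreover,
\begin{equation}\label{top}
H/FE\ \le\ \out(E/Z(E))\times\prod_Y\GL(Y),
\end{equation}
where $Y$ runs over the factors of an $H$-chief series of $F/Z$. Indeed, the common centralizer of $E$ and all the $Y$ stabilizes a normal series of~$F$. So it is nilpotent modulo $C_H(FE)=Z$, and thus lies in~$F$.

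\begin{lemma}\label{ranks}
Let $H$ be a finite irreducible linear group of degree $d$ over an algebraically closed field. Then
\begin{enumerate}
\item[(i)] $H$ has at most $d-1$ nonabelian composition factors,
\item[(ii)] if $T^l$ is a nonabelian chief factor of $H$, then $\rho(T)l<d$,
\item[(iii)] if $Y$ is a chief factor of order $r^l$, $r$ prime, then $l\le d$ and $h(Y)\le d^2r^2$,
\item[(iv)] if $H$ is reduced, then it has at most $2\log d$ nonabelian composition factors, and $|\rad(H):Z(H)|\le d^7$.
\end{enumerate}
Statements {\rm(i)--(iii)} also hold for a permutation group of degree $d+1\ge2$.
\end{lemma}
\begin{proof}
The last assertion follows from the others, because such a permutation group is a completely reducible complex linear group of degree~$d$. We use induction on $|H|+d$. If $H$ is not reduced, then $H\le H_0\wr\sym(t)$, where $t>1$ and $H_0$ is irreducible of degree $d/t$. Now (i)--(iii) follow from Lemma~\ref{wreath} and its proof, and from induction applied to $H_0$ and to the group induced on the $t$ summands.

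Let $H$ be reduced and $d>1$, and let $a$ be the number of prime factors of $e$, counted with multiplicity. By~\eqref{dim}, we have $2(a+k)\le2^{a+k}\le d$. The chief factors in $Z$ are trivial modules. Those in $F/Z$ have total rank $2a\le d$. Each of them has order at most $d^2$ and is a quotient of the permutation module on its own elements. The chief factors $T^l$ in $E/Z(E)$ satisfy (ii) by~\eqref{dim}.

The remaining factors are given by~\eqref{top}. Induction applies to the groups induced on the modules $Y$ and on the set $\{T_1,\ldots,T_k\}$. By Lemmas~\ref{wreath} and~\ref{simple}(i), a chief factor inside $\out(T)^l$ has rank at most $\rho(T)l<d$ and occurs in a permutation module of degree at most $lr^2$. This proves (ii) and (iii). It also bounds the number of nonabelian composition factors by $2(a+k)-1$, which gives (i) and the first part of~(iv).

Finally, $\rad(H)$ centralizes $E$, so $\rad(H)/F$ acts faithfully and completely reducibly on the sum of the modules~$Y$. Its order is at most $(e^2)^{9/4}$ by the P\'alfy--Wolf theorem \cite{Pal,Wolf}.
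\end{proof}

\section{Permutation groups: objects, envelopes, and witnesses}\label{sec:env}

Throughout this section, $\Sigma$ is a finite set and $W\le\sym(\Sigma)$. All algorithms run in polynomial time.

\subsection{Objects.}
An {\it object} over $\Sigma$ is a hereditarily finite set whose atoms are points of~$\Sigma$. Thus tuples, relations, permutations, and sets of them are objects. An object $\xi$ is stored as its membership digraph. Its stabilizer in $\sym(\Sigma)$ is denoted by $\aut(\xi)$. This is the automorphism group of a colored digraph, so it can be computed with the oracle~\cite{Mat}.

\begin{lemma}\label{tower}
Given a nonabelian chief factor $Y$ of $W$ and a $W$-invariant set $X\subseteq Y$, one can construct a $W$-equivariant bijection from $X$ onto a set of objects over $\Sigma$ in time polynomial in $|\Sigma|+|X|$.
\end{lemma}
\begin{proof}
Put $C=C_W(Y)$. The unique minimal normal subgroup of $W/C$ is $W$-isomorphic to~$Y$. We show that either $Y$ is $W$-isomorphic to a normal subgroup of $W$, or there is a $W$-set $\Sigma'$ of objects such that $|\Sigma'|<|\Sigma|$ and the kernel of $W$ on $\Sigma'$ lies in~$C$. In the first case $X$ becomes a set of permutations. In the second case we continue with $W^{\Sigma'}$. Objects over $\Sigma'$ are objects over~$\Sigma$, and the sizes add up along the recursion.

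If $W$ is intransitive, then one of its orbits can be taken as~$\Sigma'$. Otherwise, take a system of minimal blocks $\Delta$ with $|\Delta|>1$, so that the groups $W^\Delta$ are primitive. Let $N$ consist of the elements that fix each $\Delta$ and induce on it an element of $\soc(W^\Delta)$. If $N\not\le C$, then $N$ is a direct product of nonabelian simple groups, and one of the minimal normal subgroups of $W$ inside $N$ is $W$-isomorphic to~$Y$.

Let $N\le C$. If the socles are abelian, let $\Sigma'$ be the set of their nonidentity elements. Otherwise let $\Sigma'$ be the set of their simple factors $T$, each represented by an $\aut(T)$-class of small elements, chosen equivariantly. The kernel of $W$ on $\Sigma'$ is solvable modulo~$N$, and hence lies in~$C$.
\end{proof}

\subsection{Envelopes.}
Denote by $a(W)$ the product of the orders of the nonabelian composition factors of~$W$. Let $G\le W$. Intersecting $G$ with any chief series of $W$, we see that $a(G)\le a(W)$, with equality if and only if $G$ covers all nonabelian factors of the series.

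\begin{lemma}\label{separate}
Given $G\le W$ with $a(G)<a(W)$, one can construct an object fixed by $G$ but not by~$W$.
\end{lemma}
\begin{proof}
It suffices to find objects $\xi$ and $\eta$ such that $|\xi^G|$ is polynomially bounded and $\eta$ is fixed by $G_\xi$ but not by $W_\xi$. Indeed, the $G$-orbit of the pair $(\xi,\eta)$ is then as required. We start with the following observation.
\begin{enumerate}
\item[$(*)$] If $T$ is a nonabelian simple chief factor of $W_\xi$, and $G_\xi$ does not induce all inner automorphisms on $T$, then a suitable $\eta$ can be found.
\end{enumerate}
To see this, let $X$ be the $W_\xi$-class of a small element of $T$, regarded as a set of objects by Lemma~\ref{tower}. Suppose that $G_\xi$ and $W_\xi$ are $6$-equivalent on~$X$. Let $L_1\le L_2\le\aut(T)$ be the groups induced by the stabilizers of an $\inn(T)$-orbit $O\subseteq X$ in $G_\xi$ and~$W_\xi$. They act faithfully on a maximal block system of $L_2$ in $O$, as $6$-equivalent primitive groups. A primitive group has the same socle as its $6$-closure \cite{LPS,PS}. Hence $L_1\ge\inn(T)$, a contradiction. So one of the $G_\xi$-orbits on $X^6$ can be taken as~$\eta$.

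By the hypothesis, $G$ does not cover a simple factor $T=N_1/N_0$ of some nonabelian chief factor of~$W$. By Lemma~\ref{tower}, the group $W_1=N_W(T)$ is the stabilizer of an object. By $(*)$, we may assume that $G_1=G\cap W_1$ induces all inner automorphisms on~$T$. Extend $N_0<N_1$ to a series $N_0<N_1<N_2<\cdots<W_1$ whose factors are chief factors of~$W_1$. Take the least $j$ such that $G\cap N_j$ acts nontrivially on~$T$. This group is normal in $G_1$, so it induces all inner automorphisms. Since $T$ is not covered, $j>1$. The group
$$
B=(G\cap N_j)/(G\cap N_{j-1})
$$
acts on $T$ and embeds into $N_j/N_{j-1}$, which is therefore nonabelian.

Let $T'$ be a simple factor of $N_j/N_{j-1}$. By Lemma~\ref{tower}, the group $W_2=N_{W_1}(T')$ is the stabilizer of a pair $\xi$ of objects, and $|W:W_2|\le|\Sigma|^2$. By $(*)$, we may assume that $G_2=G\cap W_2$ induces all inner automorphisms on $T'$, for every choice of~$T'$. Then each projection of $B$ to a factor $T'$ is trivial or surjective. It follows that $B$ is a direct product of nonabelian simple groups, and that its action on $T$ has image $\inn(T)$ and the same kernel as one of these projections. For the corresponding $T'$, we obtain a $G_2$-equivariant isomorphism $f:T\to T'$.

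Let $X$ be the $\aut(T)$-class of a small element. Apply Lemma~\ref{tower} to $W_2$ and the sets $X$ and $f(X)$. The graph of $f|_X$ becomes an object $\eta$ fixed by~$G_2$. The group $N_1\le W_2$ centralizes $T'$ and acts nontrivially on $X$, so it does not fix~$\eta$.
\end{proof}

Let $G$ fix an object $\xi_0$. Start with $\xi=\xi_0$. While $a(G)<a(\aut(\xi))$, replace $\xi$ by the pair consisting of $\xi$ and the object given by Lemma~\ref{separate}. After at most $\log|\Sigma|!$ steps, we obtain a group $\widehat G=\aut(\xi)$ with
$$
G\le\widehat G\le\aut(\xi_0)\quad\text{and}\quad a(\widehat G)=a(G).
$$
We call it an {\it envelope} of~$G$.

\subsection{Witnesses.}\label{ssec:wit}
A {\it witness} for a group $G$ is a pair $(\cA,v)$, where $\cA$ is a finite affine space over a prime field, $G$ acts on $\cA$ by affine maps, and $v\in\cA$ is not fixed by~$G$. The module of translations of $\cA$ is called its {\it direction}. The action is given by matrices, and the points of $\cA$ are never listed.

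Any witness can be {\it refined} to one with irreducible direction. Take a composition series $0=M_0<M_1<\cdots$ of the direction, and the largest $j$ for which the image $v'$ of $v$ in $\cA/M_j$ is not fixed by~$G$. Then $v'+M_{j+1}/M_j$ is a $G$-invariant affine space with direction $M_{j+1}/M_j$, and $G_v\le G_{v'}<G$.

\begin{theorem}\label{perm}
Let $A,G\le\sym(\Sigma)$ fix an object $\xi_0$, and let $G\not\le A$. Using the oracle, one can find in polynomial time either
\begin{enumerate}
\item[(i)] a group $G'$ with $A\cap G\le G'<G$, or
\item[(ii)] a witness $(\cA,v)$ with $A\cap G\le G_v$, whose direction is an abelian chief factor of a group $W$ such that $G\le W\le\aut(\xi_0)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Construct envelopes $\widehat A,\widehat G\le\aut(\xi_0)$. Put $B=A$ if $G\le\widehat A$, and $B=\widehat A\cap\widehat G$ otherwise. The latter group is the stabilizer of a pair of objects, so it is computable. We have $A\cap G\le B$ and $G\not\le B$. The group $W=\langle B,G\rangle$ lies in $\widehat A$ in the first case and in $\widehat G$ in the second. Hence
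$$
a(B)=a(W)\quad\text{or}\quad a(G)=a(W).
$$
In a chief series of $W$, find a factor $Y=N_1/N_0$ with $BN_0\ne BN_1=W$. Note that $G\not\le BN_0$.

If $Y$ is abelian, then $BN_0\cap N_1$ is normal in $W$ and so equals~$N_0$. Thus $Y$ acts regularly on the cosets of $BN_0$ in~$W$. These cosets form an affine $W$-space with direction $Y$, and the point $v=BN_0$ gives~(ii).

Let $Y$ be nonabelian. It is not covered by $B$, so it is covered by~$G$, that is, $GN_0=GN_1$. Hence $D=BN_0\cap GN_0$ is the preimage of $GN_1/N_1$ under the epimorphism $BN_0\to W/N_1$. In turn, $G'=G\cap BN_0$ is the preimage of $D/N_0$ under $G\to GN_0/N_0$. So $G'$ is computable, and it gives~(i).
\end{proof}

\section{Invariant systems of linear equations}\label{sec:sys}

\subsection{Encodable modules.}
Let $\Gamma$ be a finite group. A {\it $\Gamma$-system} consists of a $\Gamma$-set $\Lambda$ of variables, an invariant subset $\Sigma\subseteq\Lambda$, and a $\Gamma$-invariant set of equations
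$$
c_1\lambda_1+\cdots+c_k\lambda_k=0,\qquad c_i\in\F_p,\ \lambda_i\in\Lambda.
$$
It is essential that an equation is the {\it ordered} sequence of its terms, on which $\Gamma$ acts termwise. The {\it size} of the system is $|\Lambda|$ plus the total length of the equations. The system {\it defines} the submodule $D\le\F_p^\Sigma$ consisting of the restrictions of its solutions to~$\Sigma$.

\begin{definition}
A $\K\Gamma$-module is $s$-encodable if it embeds into $\K\otimes(\F_p^\Sigma/D)$, where $D$ is defined by a $\Gamma$-system of size at most~$s$.
\end{definition}

In particular, every submodule of a permutation module of degree $s$ is $s$-encodable.

\begin{lemma}\label{closure}
The following statements hold.
\begin{enumerate}
\item[(i)] If $M_i$ is $s_i$-encodable for $i=1,\ldots,k$, then $M_1\otimes\cdots\otimes M_k$ is $O(ks_1\cdots s_k)$-encodable.
\item[(ii)] The module induced from an $s$-encodable module of a subgroup of index $t$ is $st$-encodable.
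\item[(iii)] If a normal $p'$-subgroup $N$ acts trivially on an $s$-encodable module, then this module is $s$-encodable for $\Gamma/N$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), we have to define the sum over $i$ of the modules $\F_p^{\Sigma_1}\otimes\cdots\otimes D_i\otimes\cdots\otimes\F_p^{\Sigma_k}$. Take a copy of the $i$th system for each choice of the other coordinates, and add the $k$ results at each point of $\Sigma_1\times\cdots\times\Sigma_k$. In (ii), take a copy of the system for each coset. In (iii), identify the variables in each $N$-orbit. The solutions of the new system are the $N$-fixed solutions of the old one, and taking $N$-fixed points is exact.
\end{proof}

\subsection{Sums and products.}
The equation $\sum_{\omega\in\Omega}f(\omega)=0$ has no invariant order of terms. The following lemma gives a substitute for it when $\Omega$ is a vector space.

\begin{lemma}\label{sum}
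Let $\Gamma$ act linearly on an $\F_p$-space $\Omega$ of dimension $\delta\ge2$. The module of functions $\Omega\to\F_p$ with zero sum is defined by a $\Gamma$-system of size $|\Omega|^{O(\log\delta)}$.
\end{lemma}
\begin{proof}
A function on $\Omega$ has zero sum if and only if it is given by a polynomial of total degree at most $b=(p-1)\delta-1$. Let $q$ be the least power of $p$ exceeding $p\delta^2$, and put $\Omega'=\F_q\otimes\Omega$. Then $|\Omega'|=|\Omega|^{O(\log\delta)}$. Introduce variables for the $\F_p$-coordinates of the values of a function $\varphi:\Omega'\to\F_q$. Require that $\varphi|_\Omega=f$ and that, for all $x,y\in\Omega'$, the function $z\mapsto\varphi(x+zy)$ on $\F_q$ is a polynomial of degree at most~$b$. After $\F_q$ is ordered, these conditions form a $\Gamma$-system of the required size.

Every polynomial $\varphi$ of degree at most $b$ satisfies the conditions on lines. Conversely, let $\varphi\ne0$ satisfy them. The lines parallel to the coordinate axes show that $\varphi$ is a polynomial of degree at most $b$ in each variable. So its total degree is less than~$q$, and its leading form does not vanish at some $y\in\Omega'$. The line $z\mapsto zy$ now shows that $\deg\varphi\le b$.
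\end{proof}

\begin{lemma}\label{double}
In the notation of Lemma~{\rm\ref{sum}}, let $X\subseteq\sym(\Omega)$ be invariant under conjugation by $\Gamma$, and let $l$ be a power of~$2$. Denote by $\fA_l$ the span of all products of $l$ elements of $X$ in $\End(\K[\Omega])$, with $\Gamma$ acting by conjugation. If $M$ is a quotient of $\fA_l$, then $M^*$ is $s$-encodable for $s=|X|\cdot|\Omega|^{O(\log\delta+\log l)}$.
\end{lemma}
\begin{proof}
Let $D_l$ be the annihilator of $\fA_l$ in $R=\F_p^{\Omega\times\Omega}$. Then $M^*\le\fA_l^*=\K\otimes(R/D_l)$, so it suffices to define~$D_l$. The module $D_1$ is given by the conditions
$$
\sum_{\omega\in\Omega}f(\omega,\omega^x)=0,\qquad x\in X,
$$
that is, by $|X|$ copies of the system from Lemma~\ref{sum}. For $f\in R$, define $f'\in R\otimes R$ by putting $f'(\alpha,\beta,\beta',\gamma)=f(\alpha,\gamma)$ if $\beta=\beta'$, and $0$ otherwise. Then $\langle f,ab\rangle=\langle f',a\otimes b\rangle$ for all matrices $a$ and~$b$. Therefore
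$$
f\in D_{2l}\quad\Leftrightarrow\quad f'\in D_l\otimes R+R\otimes D_l.
$$
Thus $D_{2l}$ is defined by $2|\Omega|^2$ copies of the system for $D_l$ and $|\Omega|^4$ equations with at most three terms. The bound follows by induction.
\end{proof}

\subsection{From systems to graphs.}

\begin{lemma}\label{graph}
Let a normal subgroup $N$ of a group $H$ be generated by an $H$-invariant set~$X$. Given an $H$-system of size $s$ defining $D$, and vectors $y,y'\in\F_p^\Sigma$, the set
$$
\{g\in H:\ y^g-y'\in D\}
$$
can be found, using the oracle, in time polynomial in $s$, $|X|$, $|H:N|$, and the input size.
\end{lemma}
\begin{proof}
Since the terms are ordered, we may introduce variables for partial sums and assume that each equation has at most three terms. Let $\Lambda^+$ be the set of all variables and equations. We may assume that $H$ is faithful on $\Lambda^+$. Construct a colored digraph $\mathfrak G(y)$ as follows. Start with the object $X$ over $\Lambda^+$. To each variable $\lambda$, attach the directed cycle on $\{\lambda\}\times\F_p$. To each equation, attach one vertex for each tuple of values satisfying it. Join this vertex to the corresponding vertices of the cycles by arcs colored by the positions of the terms. Finally, mark the vertices $(\sigma,y(\sigma))$, $\sigma\in\Sigma$.

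An extension of $g\in H$ to the cycles has the form $(\lambda,a)\mapsto(\lambda^g,a+z(\lambda^g))$. It extends to the vertices attached to the equations if and only if $z$ is a solution of the system. It takes the marks of $\mathfrak G(y)$ to those of $\mathfrak G(y')$ if and only if $y^g+z|_\Sigma=y'$. Thus the required set is $H\cap C$, where $C$ consists of the permutations of $\Lambda^+$ induced by the isomorphisms $\mathfrak G(y)\to\mathfrak G(y')$.

The oracle finds~$C$. If $C$ is not empty, then it is a coset of a group that fixes $X$ and therefore normalizes~$N$. So $C$ can be intersected with each coset of $N$ in $H$ in polynomial time.
\end{proof}

\section{Encoding an irreducible module}\label{sec:enc}

The aim of this section is to prove the following theorem.

\begin{theorem}\label{encode}
Let $\Gamma$ be a section of $\sym(n)$, and let $M$ be an irreducible $\K\Gamma$-module with $h(M)\le n^4$. Then there are a subgroup $S$ of moderate index and a nonzero quotient $P$ of $M|_S$ such that $P^{\otimes4}$ is $s$-encodable for a moderate~$s$. The subgroup, the quotient, and the encoding can be found in moderate time.
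\end{theorem}

\subsection{Cross characteristic.}
A linear or projective module is said to be {\it monomial} if it is a direct sum of lines permuted by the group. The next lemma explains the fourth power in Theorem~\ref{encode}.

\begin{lemma}\label{pauli}
Let $Y\le\PGL(P)$ be an elementary abelian $r$-group, $r\ne p$, whose elements are represented by a basis of $\End(P)$. Then $P^{\otimes4}$ is monomial for the normalizer of~$Y$.
\end{lemma}
\begin{proof}
The group $Y\oplus Y$ is represented by a basis $\{e_u\}$ of $\End(P_2)$, where $P_2=P\otimes P$. Commutators define a nondegenerate alternating form on $Y\oplus Y$. The contragredient operators $e_u^*$ on $P_2^*$ define the opposite form. Choose $a,b\in\F_r$ with $a^2+b^2=-1$. The map
$$
\theta(y_1,y_2)=(ay_1+by_2,\ by_1-ay_2)
$$
changes the sign of the form and commutes with the normalizer of~$Y$. An irreducible projective representation of $Y\oplus Y$ is determined by its commutator form. Hence there is an isomorphism $\beta:P_2\to P_2^*$ that transforms each $e_u$ into a multiple of $e^*_{\theta(u)}$. All such isomorphisms are exactly the nonzero multiples of the maps $\beta\circ e_u$. Thus the normalizer permutes the lines spanned by these maps, which form a basis of $\Hom(P_2,P_2^*)=(P^{\otimes4})^*$.
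\end{proof}

Fix a sufficiently large constant $c_1$. A section of $\sym(n)$ is said to be {\it $p$-tame} if each of its nonabelian simple sections $T$ is of Lie type in a characteristic other than $p$ or satisfies $\mu(T)\le(\log n)^{c_1}$.

\begin{lemma}\label{cross}
Let $\Gamma$ be $p$-tame, and let $U$ be an irreducible projective $\K\Gamma$-module of dimension $d\le n^4$. Then there are a subgroup $S$ of index $d^{O(\log\log n)}$ and a nonzero quotient $P$ of $U|_S$ such that $P^{\otimes4}$ is monomial.
\end{lemma}
\begin{proof}
We describe a recursion. A step replaces the current pair $(\Gamma,U)$ by one or two new pairs, and may set aside tensor factors of the kind considered in Lemma~\ref{pauli}. If the step divides the product of the current dimensions by $g$, then it passes to a subgroup of index $(g\log n)^{O(1)}$. Before each step, we replace $U$ by an irreducible quotient and $\Gamma$ by its image in $\PGL(U)$. The recursion stops at dimension~$1$.

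{\it Case 1: $\Gamma$ has an abelian minimal normal subgroup $Y$.} This is a $p'$-group, and the commutator form on it is zero or nondegenerate. If the form is zero, then $U$ is induced from one of the $g>1$ weight spaces of the preimage of~$Y$. We pass to this space and its stabilizer. Otherwise $U=P_1\otimes U_1$, where $P_1$ is as in Lemma~\ref{pauli} and $Y$ acts on $U_1$ by scalars. We set $P_1$ aside and pass to $(\Gamma,U_1)$.

{\it Case 2: $\Gamma$ has a nonabelian minimal normal subgroup $Y=T_1\times\cdots\times T_k\ne\Gamma$.} If $Y$ is not homogeneous, we pass to a homogeneous component and its stabilizer. Otherwise $2^k\le\dim U$. The subgroup $T_1\times C_\Gamma(T_1)$ has index at most $k|\out(T_1)|\le(\log n)^{O(1)}$, and $U$ has an irreducible quotient $U_1\otimes U_2$ for it. We pass to the pairs $(T_1,U_1)$ and $(C_\Gamma(T_1),U_2)$.

{\it Case 3: $\Gamma=T$ is nonabelian simple.} If $\mu(T)\le(\log n)^{c_1}$, take a small $p'$-element~$x$. Its lift has at least two eigenspaces, which are permuted by $C_T(x)$. We pass to a smallest eigenspace and its stabilizer in $C_T(x)$. The index is at most $\mu(T)^cg$.

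Otherwise $T$ is of Lie type in a characteristic $r\ne p$. If its rank is bounded, then $|T|\le(\dim U)^{O(1)}$ by Lemma~\ref{simple}(iii), and we pass to the identity subgroup.

Let $T$ be classical of large rank, and regard $U$ as a module of its covering group. Let $\Gamma_1$ be the stabilizer of a singular point of the natural module (of any point in the linear case), and let $Q=O_r(\Gamma_1)$. Denote by $L$ the derived subgroup of a Levi factor. Then $L$ is quasisimple, $[Q,L]=Q$, and $\Gamma_1$ has index $\mu(L/Z(L))^{O(1)}$. Take an irreducible quotient $U_1$ of $U|_{\Gamma_1}$ on which $Q$ acts nontrivially. Apply Case~1 to it repeatedly, choosing $Y$ in the image of the intersection of $Q$ with the current subgroup, until this image is trivial. As a result, $U_1$ is induced from a module $P_2\otimes U_2$ of a subgroup $\Gamma_2$, where $P_2$ has been set aside and $Q\cap\Gamma_2$ acts on $U_2$ by scalars. We pass to $(\Gamma_2,U_2)$.

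Put $g_1=|\Gamma_1:\Gamma_2|\dim P_2\le g$. By Mackey's formula, $U_1|_Q$ is a multiple of a module of dimension~$g_1$. So it has at most $g_1$ distinct irreducible constituents, all nontrivial and of degree at most~$g_1$. Either $L$ permutes them nontrivially, or it acts projectively on each of them. In the latter case the action is nontrivial because $[Q,L]=Q$. In both cases $\mu(L/Z(L))\le g_1^{O(1)}$ by Lemma~\ref{simple}(iii). Hence the index of $\Gamma_2$ is $g^{O(1)}$.

Each step either has $g\ge2$, or splits a dimension into two factors greater than~$1$, or is a step of Case~2 followed by a step of Case~3. So there are $O(\log d)$ steps, and the total index is $d^{O(1)}(\log n)^{O(\log d)}$. Let $S$ be the pullback of the final subgroups. The tensor product $P$ of all factors set aside is a quotient of $U|_S$ as a projective module, and $P^{\otimes4}$ is monomial by Lemma~\ref{pauli}.
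\end{proof}

\begin{lemma}\label{altern}
Let $T$ be quasisimple with $T/Z(T)=\alt(m)$, $m>(\log n)^3$. Let $U$ be a faithful irreducible $\K T$-module of dimension $d\le n^4$. Then the restriction of $U$ to some subgroup of index at most $d^8$ has a trivial one-dimensional quotient.
\end{lemma}
\begin{proof}
Take $b=\lfloor m/4\rfloor$ disjoint $4$-sets. If $Z(T)\ne1$, then $p$ is odd, and the product of the Klein groups on these sets lifts to an extraspecial group of order $2^{1+2b}$. This gives $d\ge2^b$, which is impossible. So $T=\alt(m)$. Let $Q_i$ be the Klein group on the $i$th set if $p$ is odd, and a group of order~$3$ on this set if $p=2$.

Among the linear characters of $Q_1\times\cdots\times Q_b$ occurring in $U$, choose $\chi$ that is nontrivial on as many factors as possible, say on $Q_1,\ldots,Q_k$. It has at least $2^{k-1}\binom bk$ conjugates, so this number is at most~$d$. Hence $k\le1+\log d$ and $m^{k/2}\le(b/k)^k\le d$. The pointwise stabilizer $S=\alt(m-4k)$ of the first $k$ sets has index at most $m^{4k}\le d^8$. The $\chi$-weight space of $Q_1\times\cdots\times Q_k$ is a direct summand of $U|_S$. By the choice of $\chi$, the group $Q_{k+1}$ acts trivially on it. Since $S$ is simple, so does~$S$.
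\end{proof}

\subsection{Defining characteristic.}
In the next two lemmas, $T$ is a simply connected classical group in characteristic $p$, whose natural module $V$ has sufficiently large dimension~$d$.

\begin{lemma}\label{support}
Let $R<T$ have index $m$. Then either $|T|\le m^{O(1)}$, or every composition factor of $\K[T/[R,R]]$ occurs in $\K[V^t]$, where $|V|^t\le m^{O(1)}$.
\end{lemma}
\begin{proof}
We may assume that $m\le|T|^\varepsilon$ for a sufficiently small constant $\varepsilon>0$. An orthogonal group in characteristic~$2$ may be replaced by $\Sp(V)$, in which it has index $O(|V|)\le m^{O(1)}$.

Write $R_1\preceq R_2$ if each composition factor of $\K[T/R_1]$ occurs in $\K[T/R_2]$. This holds if $R_2\le R_1$. It also holds if there is a $p$-subgroup $Q$, normalized by both groups, such that
\begin{equation}\label{levi}
R_1Q=R_2Q\quad\text{and}\quad R_2\cap Q=1.
\end{equation}
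Indeed, put $B=R_1Q$ and let $B$ act on $\K[Q]$ by conjugation. As an $R_1$-module, $\K[B/R_1]$ is a quotient of $\K[Q]$. As an $R_2$-module, $\K[B/R_2]$ is isomorphic to $\K[Q]$. Since $Q$ acts trivially on the irreducible $B$-modules, they remain irreducible and distinct on $R_1$ and on~$R_2$. So each composition factor of $\K[B/R_1]$ occurs in $\K[B/R_2]$, and it remains to induce to~$T$.

Let $Q\rtimes L$ be a parabolic subgroup, possibly $T$ itself, that is minimal subject to containing~$R$. Put $R_0=RQ\cap L$. By~\eqref{levi}, we have $[R,R]\preceq[R_0,R_0]$. Since $|Q|\le|T:QL|\le m$, the index of $R_0$ is at most~$m^2$. The group $R_0$ lies in no proper parabolic subgroup of~$L$. So in the linear case, $V$ is a direct sum of irreducible $R_0$-subspaces. In the other cases, $V$ is an orthogonal sum of irreducible subspaces and of a subspace spanned by two dual totally singular invariant subspaces.

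Compare $|R_0|$ with the order of the stabilizer of this decomposition. It follows that one of the irreducible summands $V_1$ has codimension $k<d/3$, where $|V|^k\le m^{O(1)}$. Moreover, $R_0^{V_1}$ has index less than $|I|^{1/3}$ in the isometry group $I$ of $V_1$ (in the linear case, $I=\GL(V_1)$). By Aschbacher's theorem~\cite{Asch} and Liebeck's order bounds~\cite{Lie85}, an irreducible subgroup of such index has a quasisimple normal subgroup $K$, where either $K=[I,I]$, or $p=2$, $I$ is symplectic, and $K=\Omega^\pm(V_1)$. The group induced by $R_0$ on the complement of $V_1$ has order less than $|K/Z(K)|$. Therefore $[R_0,R_0]$ contains the group $K$ acting trivially on this complement. (For a spin group $T$, it contains the full preimage of $K$, since that preimage is perfect.)

In the exceptional symplectic case, apply~\eqref{levi} to the stabilizer in $K$ of a nonsingular vector. This gives $K\preceq\Sp(V_2)$, where $V_2$ is a nondegenerate subspace of codimension~$2$ in~$V_1$. Thus in all cases $[R,R]\preceq K_0$, where $K_0$ is the pointwise stabilizer of at most $k+2$ vectors and $k$ covectors. The permutation modules of $V$ and $V^*$ have the same Brauer character, so $t=2k+2$ is as required.
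\end{proof}

\begin{lemma}\label{unitary}
Let $T=\SU(V)$, and let $U$ be a composition factor of $\K[V^t]$. Then $U$ extends to a composition factor of the $\SL(V)$-module $\K[V^{10t}]$.
\end{lemma}
\begin{proof}
Let $V=\F_{q^2}^d$, where $q=p^f$. We work with rational modules of $\SL_d(\K)$. The group $T$ is the fixed subgroup of the endomorphism $\sigma$ composed of the $q$th power map and the inverse transpose. Denote by $L(\lambda)$ the irreducible module with highest weight $\lambda$, and by $M^{(i)}$ the $i$th Frobenius twist of~$M$. We use Steinberg's restriction and tensor product theorems (see~\cite{Hum}). In particular, $U=L(\lambda)|_T$ with $\lambda$ being $q$-restricted.

Let $B=\K[x_1,\ldots,x_d]/(x_1^p,\ldots,x_d^p)$ be the truncated symmetric algebra of $\K^d$. It is self-dual. The filtration by degree shows that the $\SL(V)$-modules $\K[V]$ and $\bigotimes_{i<2f}B^{(i)}$ have the same composition factors. Hence $U$ occurs in the restriction to $T$ of
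$$
C=\bigotimes_{i<f}(B^{(i)})^{\otimes2t},
$$
and all $\SL(V)$-composition factors of $C$ occur in $\K[V^{2t}]$.

First we show that all twists of the exterior powers $\Lambda^k$ of $\K^d$ occur in the $\SL(V)$-module $\K[V^2]$. Let $\zeta$ be a primitive complex $p$th root of unity. The following polynomial is a linear combination of the $\GL_d$-characters of the bihomogeneous parts of $B\otimes B$:
$$
\prod_i\frac{(1-x_i^p)^2}{(1-x_i)(1-\zeta x_i)}=\prod_i(1-x_i^p)\cdot\prod_iu(x_i).
$$
Here $u$ is a polynomial of degree $p-2$ with $u(0)=1$. The first product on the right is the alternating sum of the characters of $(\Lambda^k)^{(1)}$. The second is a combination of irreducible characters whose highest weights have all entries less than $p$, and the trivial character has coefficient~$1$. By the tensor product theorem, the character of $(\Lambda^k)^{(1)}$ has coefficient $\pm1$ in the whole expression. So this module occurs in $B\otimes B$, and hence in $\K[V^2]$. The latter module is invariant under twisting.

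Next, define the additive function
$$
\tau(M)=\sum_\nu\,[M\otimes L(\nu):L(\lambda)\otimes L(\nu)^\sigma],
$$
where $\nu$ runs over the dominant weights. By the tensor product theorem, both $\tau(M\otimes N^\sigma)$ and $\tau(M\otimes N)$ are equal to
$$
\sum_{\nu,\kappa}\,[M\otimes L(\nu):L(\lambda)\otimes L(\kappa)^\sigma]\cdot[N\otimes L(\kappa):L(\nu)].
$$
We claim that $\tau(M)\ge[M|_T:U]$. It suffices to consider irreducible~$M$. If $M$ is $q$-restricted, use the term $\nu=0$. Otherwise $M=M_0\otimes N^\sigma$ with $N$ nontrivial. The module $M_0\otimes N$ has the same restriction to $T$, the same value of $\tau$, and weights of smaller height, so the claim follows by induction.

Thus $L(\lambda)\otimes L(\nu)^\sigma$ occurs in $C\otimes L(\nu)$ for some~$\nu$. Put $w=\nu_1-\nu_d$. Comparing the largest differences between two coordinates of a weight, we get $qw\le2t(q-1)+w$, that is, $w\le2t$. The module $L(\nu)$ occurs in a tensor product of $w$ exterior powers. Since $(L(\nu)^\sigma)^*=L(\nu)^{(f)}$, the module $L(\lambda)$ occurs in $C\otimes L(\nu)\otimes L(\nu)^{(f)}$. Hence it occurs in $\K[V^{2t+4t+4t}]$.
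\end{proof}

\begin{lemma}\label{defining}
Let $T$ be quasisimple with $T/Z(T)$ of Lie type in characteristic~$p$. Let $R<T$ have index $m\le n^8$, and let $U$ be a composition factor of $\K[T/[R,R]]$. Then there are a subgroup $S$ of index $m^{O(1)}$ and a nonzero quotient $P$ of $U|_S$ such that $P^{\otimes4}$ is $m^{O(\log\log n)}$-encodable.
\end{lemma}
\begin{proof}
If $|T|\le m^{O(1)}$, take $S=1$ and $\dim P=1$. This covers the groups of bounded rank. By Lemmas~\ref{closure}(iii) and~\ref{support}, we may now assume that $T$ is simply connected classical and $U$ occurs in $\K[V^t]$, where $|V|^t\le m^{O(1)}$. In particular, $\dim_{\F_p}V^t=O(\log n)$.

Let $T$ be linear or unitary. We take $S=T$ and $P=U$. By Lemma~\ref{unitary}, it suffices to consider $T=\SL(V)$. The module $U^*$ also occurs in $\K[V^t]$. The irreducible $\K$-modules of the multiplicative monoid $\End(V)$ remain irreducible on $\GL(V)$~\cite{Kuhn}, and hence on $\SL(V)$. So $U^*=M_1/M_0$ for some $\End(V)$-submodules $M_0<M_1$ of $\K[V^t]$.

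Let $V_0$ be a copy of $V$ with the trivial action of $T$, and put $\Omega=(V\oplus V_0)^t$. For a linear map $\varphi:V_0\to V$, let $x_\varphi$ act on each component of $\Omega$ by $(v,w)\mapsto(v+w\varphi,w)$. Let $X$ consist of the $x_\varphi$ with $\varphi$ of rank at most~$1$, and take a power of two $l$ with $d\le l<2d$. Then $\fA_l$ is spanned by all the $x_\varphi$. Choose $u\in M_1\setminus M_0$, and regard it as a $T$-fixed element of $\K[V_0^t]\le\K[\Omega]$. Applying an operator to $u$ and projecting $\Omega$ onto $V^t$, we get a $T$-homomorphism $\fA_l\to M_1$ whose image contains~$u$. Thus $U^*$ is a quotient of $\fA_l$, and Lemmas~\ref{double} and~\ref{closure}(i) apply.

Let $T$ be symplectic or orthogonal. If $T$ is orthogonal of even dimension, let $S$ be the stabilizer of a nonsingular vector; otherwise let $S=T$. Then $S^V$ is quasisimple of type $B$ or~$C$, so its irreducible $\K$-modules are self-dual. Let $P$ be an irreducible quotient of $U|_S$. Put $\Omega=V^t$, and let $X$ consist of the identity and the preimage in $S^V$ of a class of small elements of its simple quotient. By~\cite{LSh}, every element of this quotient is a product of $O(d)$ elements of the class. So for some $l=O(d)$, the action on the subquotient $P$ maps $\fA_l$ onto $\End(P)$. By Lemma~\ref{double}, the module $\End(P)^*\cong P\otimes P$ is $m^{O(\log\log n)}$-encodable, and so is its tensor square.
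\end{proof}

\subsection{Proof of Theorem~\ref{encode}.}
Passing to a subgroup of index at most $\dim M$ and a direct summand of $M$, we may assume that the group $H$ induced on $M$ is reduced. Let $T_1,\ldots,T_k$ be its components, and put $T_0=C_H(E(H))$. By~\eqref{dim}, we have $k\le4\log n$. Hence, by Lemma~\ref{simple}(i), the image of the natural homomorphism
$$
T_0\times T_1\times\cdots\times T_k\to H
$$
has moderate index. The kernel is a central $p'$-group, because $O_p(H)=1$. By Lemma~\ref{closure}(iii), we may work with the direct product. Take an irreducible quotient $U_0\otimes\cdots\otimes U_k$ of~$M$. For $j\ge1$, the module $U_j$ is faithful.

Let $J$ consist of those $j\ge1$ for which $T_j/Z(T_j)$ is of Lie type in characteristic~$p$. By~\eqref{top}, the group $T_0/F(H)$ embeds into a product of linear groups of degree $O(\log n)$ in characteristics other than~$p$. A simple group of Lie type with $\mu\le n$ has a faithful representation of degree $O(\log^2n)$ in its own characteristic. So, by Lemma~\ref{simple}(iii), each $T_j$ with $j\notin J$ is $p$-tame or is covered by Lemma~\ref{altern}.

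Apply Lemmas~\ref{cross} and~\ref{altern} to these factors. We get a subgroup of moderate index in $\prod_{j\notin J}T_j$, and a quotient $P_0$ of $\bigotimes_{j\notin J}U_j$ such that $P_0^{\otimes4}$ is monomial. The character by which the stabilizer of a line acts on it occurs in a permutation module of degree at most $n^{16}$. By Lemma~\ref{faithful}, its order is at most $n^{16}$. Therefore $P_0^{\otimes4}$ embeds into a permutation module of degree at most $n^{32}$.

Now put $L=\prod_{j\in J}T_j$. The module $\bigotimes_{j\in J}U_j$ occurs in $\K[L/R]$ for some subgroup $R$ of index at most~$n^4$. Let $R_j^+$ and $R_j^-$ be the projections to $T_j$ of $R\cap\prod_{i\ge j}T_i$ and $R\cap\prod_{i\le j}T_i$, respectively. Then
$$
\prod_j|T_j:R_j^+|=\prod_j|T_j:R_j^-|=|L:R|\quad\text{and}\quad[R_j^+,R_j^-]\le R.
$$
Put $R_j=R_j^+\cap R_j^-$ and $m_j=|T_j:R_j|$. It follows that $\prod_jm_j\le n^8$ and that $U_j$ occurs in $\K[T_j/[R_j,R_j]]$. In particular, $m_j>1$. Lemma~\ref{defining} gives subgroups of index $m_j^{O(1)}$ and quotients $P_j$ whose fourth powers are $m_j^{O(\log\log n)}$-encodable. By Lemma~\ref{closure}(i), the product $S$ of all the subgroups found and the module $P=P_0\otimes\bigotimes_{j\in J}P_j$ are as required.

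It remains to discuss the running time. The proofs of Lemmas~\ref{pauli}--\ref{altern} are algorithms. They involve only minimal normal subgroups, natural actions of simple groups, stabilizers of moderate index, and linear algebra. The module $M$ is defined over a field of degree at most $n^4$ over~$\F_p$. A step that divides the dimension by $g$ needs a field extension of degree $g^{O(1)}$, so all fields have polynomial degree. The groups $R$ and $R_j$ need not be known. For $j\in J$, we construct the system from the proof of Lemma~\ref{defining} for $t=1,2,\ldots$, and test by linear algebra whether the homomorphisms from $P_j^{\otimes4}$ to the resulting quotient module have zero common kernel. If they do, at most $\dim P_j^{\otimes4}$ copies of the system give an encoding. We take the identity subgroup instead if $T_j$ has bounded rank or $|V|^t$ exceeds $|T_j|$. By the above proof, the search ends while $|V|^t\le m_j^{O(1)}$.\qed

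\section{Proof of Theorem~\ref{main}}\label{sec:main}

We first treat a reduced group, and then use it to replace a witness by a simpler one. The Main Algorithm iterates this step. By the {\it absolute dimension} of an irreducible $\F_p$-module we mean the dimension of its absolutely irreducible constituents. The group induced on the module is said to be reduced if it is reduced on such a constituent.

\subsection{The case of a reduced group.}

\begin{lemma}\label{local}
Let a section $H$ of $\sym(n)$ act on an affine space $\cA$ over~$\F_p$. Assume that the direction $M$ is faithful and irreducible, $h(M)\le n^4$, and $H$ is reduced. Then there is an $H$-equivariant map $\varepsilon$ from $\cA$ to an $H$-set with the following properties:
\begin{enumerate}
\item[(i)] $\varepsilon$ is not constant on any set that affinely spans $\cA$,
\item[(ii)] given $u,u'\in\cA$, the set $\{g\in H:\ \varepsilon(u)^g=\varepsilon(u')\}$ can be found in moderate time, using the oracle.
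\end{enumerate}
\end{lemma}
\begin{proof}
If $H=1$, take the identity map. Let $H\ne1$. By Lemmas~\ref{faithful} and~\ref{ranks}(iv), the group $\rad(H)$ has order $n^{O(1)}$, and the socle $N/\rad(H)$ of $H/\rad(H)$ has $O(\log n)$ simple factors. By Lemma~\ref{simple}(i), the index $|H:N|$ is moderate. The group $N$ is generated by an $H$-invariant set of size $n^{O(1)}$. Namely, take $\rad(H)$ together with the preimage of one $H$-class of small elements from each minimal normal subgroup of $H/\rad(H)$. So Lemma~\ref{graph} applies, in moderate time, to any $H$-system of moderate size.

Choose a nonidentity $p'$-element $x\in H$ with $|x^H|\le n^{O(1)}$. It can be taken in $F(H)$ if $F(H)\ne1$, and in a simple factor of $\soc(H)$ otherwise. The space $\cA/C_M(x)$ has positive dimension and a unique $x$-fixed point. Taking this point as the origin, we turn the space into a module of $C_H(x)$. Extend the scalars to $\K$, take an irreducible quotient, and apply Theorem~\ref{encode} to it. We obtain a subgroup $S$ of moderate index in $H$, a module $P$, and an $S$-equivariant affine map $\pi:\cA\to P$ whose image is an $\F_p$-subspace spanning $P$ over~$\K$.

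If $\dim P=1$, put $\varepsilon_0=\pi$. In this case $P$ embeds into a permutation module of degree at most $n^4$ by Lemma~\ref{faithful}. If $\dim P>1$, put $\varepsilon_0(u)=\pi(u)^{\otimes4}$. In both cases $\varepsilon_0$ satisfies~(i), because vectors with the same fourth tensor power lie on one line. The values of $\varepsilon_0$ lie in a module $\F_q\otimes(\F_p^\Sigma/D)$, which is a direct sum of polynomially many copies of $\F_p^\Sigma/D$. Let $\varepsilon(u)$ be the function $g\mapsto\varepsilon_0(u^{g^{-1}})$ on~$H$. It belongs to the induced module, so (ii) follows from Lemmas~\ref{closure}(ii) and~\ref{graph}.
\end{proof}

\subsection{The descent.}
Let $G\le\sym(n)$. A witness $(\cA,v)$ for $G$ is said to be {\it admissible} if its direction $M$ is irreducible, has characteristic $p\le n$ and absolute dimension $d\le n$, and satisfies $h(M)\le n^4$. Its {\it weight} is defined to be $2d+1$ if $G$ fixes a point of $\cA$, and $2d$ otherwise.

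\begin{theorem}\label{descent}
Given an admissible witness $(\cA,v)$ for $G$, one can find in moderate time, using the oracle, either a group $G'$ with $G_v\le G'<G$, or an admissible witness $(\cA',v')$ of smaller weight with $G_v\le G_{v'}$.
\end{theorem}
\begin{proof}
If $G$ induces a nonzero translation on $\cA$, then it induces all translations. In this case $G_v$ is generated by the kernel of the action and the generators of $G$ corrected by translations, and we take $G'=G_v$. So assume that $G$ induces no nonzero translations.

{\it Passing to a reduced group.} We construct a subgroup $G_1$ of index $t$ and a surjective $G_1$-equivariant affine map $\psi:\cA\to\cA_1$ with the following properties:
\begin{itemize}
\item the direction $M_1$ of $\cA_1$ is irreducible of absolute dimension $d_1=d/t$,
\item the group $H$ induced on $\cA_1$ contains no nonzero translations,
\item $H$ is reduced.
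\end{itemize}
Start with $G_1=G$. If $H$ is not reduced, take a subgroup $N$ from the list~\eqref{list} that is not homogeneous on an absolutely irreducible constituent of~$M_1$. Let $H_2$ be the stabilizer of a homogeneous component. Let $M_2$ be an irreducible quotient of $M_1|_{H_2}$ having this component as a constituent, and let $\cA_2$ be the corresponding quotient of~$\cA_1$. The kernel $K$ of $H_2$ on $M_2$ acts on $\cA_2$ by translations. The group $K\cap N$ is normal in $N$, so it is a product of components and an abelian $p'$-group. Hence $[K,N]\le K\cap N$ acts trivially on~$\cA_2$, which means that the translations induced by $K$ are fixed by~$N$. But $M_1|_N$ is semisimple without trivial constituents, so these translations are zero. We pass to $H_2$ and $\cA_2$ and repeat until the group is reduced.

We shall need the following fact:
\begin{equation}\label{split}
\rad(H)\ne1\quad\Rightarrow\quad G\text{ fixes a point of }\cA.
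\end{equation}
Indeed, in this case $H$ has a nonidentity normal $p'$-subgroup. Its unique fixed point in $\cA_1$ is fixed by $H$, so $\cA_1$ can be identified with~$M_1$. Then $\psi$ embeds $\cA$ into the module induced from~$M_1$. This module is semisimple, because the absolutely irreducible constituents of $M_1$ induce to those of~$M$. An invariant affine subspace of a semisimple module contains a fixed point.

Let $\varepsilon$ be the map given by Lemma~\ref{local} for $H$ and $\cA_1$, and put
$$
f(g)=\varepsilon(\psi(v^{g^{-1}})),\qquad g\in G.
$$
Then $f(gx)=f(g)$ for $x\in G_v$, and $f(xg)=f(g)^{x^{-1}}$ for $x\in G_1$. Since $M$ is irreducible, the orbit $v^G$ spans $\cA$, and so $f$ is not constant. Using Lemma~\ref{local}(ii), we sort the $t$ cosets $G_1g$ according to the $H$-orbit of $f(g)$.

{\it Case 1: more than one orbit occurs.} The cosets corresponding to one of the orbits form a set fixed by $G_v$ but not by~$G$. Apply Theorem~\ref{perm}, with $\xi_0=\varnothing$, to the action of $G$ on the cosets and the stabilizer of this set in $\sym(t)$. If it returns a subgroup, take its preimage as~$G'$. Otherwise it returns a witness whose direction is a chief factor of a group of degree $t\le d$. By Lemma~\ref{ranks}(iii), the refinement of this witness is admissible and has absolute dimension less than~$d$.

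In the remaining cases, the values of $f$ form a single $H$-orbit. Choose a value $y$ and coset representatives $g_1,\ldots,g_t$ with $f(g_i)=y$ for all~$i$. Compute the stabilizer $S=H_y$. It is a proper subgroup of $H$, because $f$ is not constant. The representatives define the usual homomorphism
$$
G\to H\wr\sym(t).
$$
It maps $G_v$ into $S\wr\sym(t)$, whereas the stabilizer of a coordinate in $G$ induces the whole group $H$ on that coordinate.

{\it Case 2: $S\rad(H)=H$.} There is an abelian chief factor $Y=N_1/N_0$ of $H$ with $SN_0\ne SN_1=H$. As in the proof of Theorem~\ref{perm}, the cosets of $SN_0$ form an affine space $\mathcal B$ with direction $Y$, on which $H$ is transitive. The group $G$ has no fixed point in $\mathcal B^t$, while $G_v$ fixes the point $(SN_0,\ldots,SN_0)$. Let $(\cA',v')$ be the refinement of this witness. By Lemma~\ref{ranks}(iii), we have $\dim\mathcal B^t\le td_1=d$. Also, the direction of $\cA'$ occurs in a permutation module of degree at most $td_1^2n^2\le n^4$. So the new witness is admissible. Either its absolute dimension is less than $d$, or $\cA'=\mathcal B^t$. Hence its weight is at most~$2d$. The old weight is $2d+1$ by~\eqref{split}.

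{\it Case 3: $S\rad(H)\ne H$.} Use bars for images modulo $\rad(H)$. Let $X$ be the union of one $\ov H$-class of small elements from each minimal normal subgroup of $\ov H$. Then $\ov H$ acts faithfully on~$X$. The group $G$ acts through $\ov H\wr\sym(t)$ on the set $\Sigma=X\times\{1,\ldots,t\}$, which has polynomial size. The group $A=\ov S\wr\sym(t)$ contains $G_v^\Sigma$ but not~$G^\Sigma$.

Call the sets $(X\cap T)\times\{i\}$, where $T$ is a simple factor of $\soc(\ov H)$, the {\it cells}. Let $\xi_0$ consist of the ordered list of the $G$-orbits on $\Sigma$ and the set of all triples
$$
((x,i),\ (z,i),\ (z^{-1}xz,i))
$$
lying in one cell. Both $A$ and $G$ fix~$\xi_0$. Apply Theorem~\ref{perm}. If it returns a subgroup, we are done. Otherwise we get a witness whose direction is an abelian chief factor $Y$ of a group $W$ with $G^\Sigma\le W\le\aut(\xi_0)$.

The group $W$ permutes the cells. The stabilizer of a cell preserves conjugation in it, so it acts on the cell as a subgroup of $\aut(T)$. This subgroup contains $\inn(T)$, because $W\ge G^\Sigma$. It follows that the elements of $W$ fixing every cell and acting on it as inner automorphisms form a direct product of nonabelian simple groups. Hence $Y$ is a chief factor of the image of $W$ in $\out(T)\wr\sym(tl)$, for some minimal normal subgroup $T^l$ of $\ov H$. By Lemmas~\ref{simple}(i), \ref{wreath}, and~\ref{ranks},
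$$
\dim Y\le\rho(T)\,tl<td_1=d\quad\text{and}\quad h(Y)\le d^2r^2,
$$
where $r\le n$ is the characteristic of~$Y$. So the refinement of the witness is admissible and has smaller weight.
\end{proof}

\subsection{The Main Algorithm.}
We now combine Theorems~\ref{perm} and~\ref{descent}.

\medskip
\centerline{\bf Main Algorithm}
\medskip

\noindent{\bf Input:} groups $A,G\le\sym(\Omega)$, $|\Omega|=n$.

\noindent{\bf Output:} the group $A\cap G$.

\medskip

\noindent{\bf Step 1.} If $G\le A$, then output $G$.\smallskip

\noindent{\bf Step 2.} Apply Theorem~\ref{perm} to $A$, $G$, and $\xi_0=\varnothing$. If the result is a witness, refine it (Subsection~\ref{ssec:wit}).\smallskip

\noindent{\bf Step 3.} While the current result is a witness, apply Theorem~\ref{descent} to it.\smallskip

\noindent{\bf Step 4.} Now the result is a subgroup $G'$. Set $G:=G'$ and go to Step~1.\qed

\begin{theorem}
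The Main Algorithm finds the group $A\cap G$ in time $n^{O(\log\log n)}$, using an oracle for graph isomorphism.
\end{theorem}
\begin{proof}
A witness obtained at Step~2 is admissible by Lemma~\ref{ranks}(iii). Its weight is at most $2n+1$, so Step~3 ends after $O(n)$ applications of Theorem~\ref{descent}. The point of every witness that occurs is fixed by $A\cap G$. Hence $A\cap G\le G'<G$ at Step~4. Thus a round preserves $A\cap G$ and at least halves $|G|$. After at most $\log n!$ rounds, each taking moderate time, we have $G\le A$, and the output is correct.
\end{proof}

This proves Theorem~\ref{main} for group intersection. The other Luks problems reduce to it in polynomial time \cite{Hof,Luks93}.

\end{document}
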